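\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\sm}{\mathsf{p}}
\newcommand{\ta}{\tilde a}
\newcommand{\tb}{\tilde b}
\newcommand{\up}{{\uparrow}}
\newcommand{\dn}{{\downarrow}}
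\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dg}{dg}

\begin{document}

\title{A Volume Law for the Eigenstates of the XXZ Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the bipartite entanglement entropy (EE) of the Bethe eigenstates of the periodic spin-$1/2$ Heisenberg XXZ chain of length $L$, for any anisotropy $\Delta>0$. At every nonzero temperature, we show that all of these states outside a set of exponentially small Gibbs weight satisfy a volume law: the EE of $\ell\leq L/2$ consecutive spins is at least $c\ell$. We also show that for $\ell$ proportional to $L$, the EE stays below the thermodynamic entropy by an amount proportional to $L$.

At infinite temperature, both effects were found numerically by LeBlond, Mallayya, Vidmar and Rigol \cite{LMVR}. The result is the counterpart at positive energy density of the logarithmic upper bounds at bounded energy in \cite{BW,ARFS,FO}.
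\end{abstract}

\maketitle

\section{Introduction}

We are going to prove that typical highly excited eigenstates of the spin-$1/2$ Heisenberg XXZ chain obey a volume law, which means that their bipartite entanglement entropy (EE) is proportional to the length of the subchain. The EE is a standard test for many-body localization: eigenstates of a localized chain should satisfy an area law, while those of a chain without disorder should satisfy a volume law once their energy is proportional to the system size \cite{BN}. It is the second of these expectations that concerns us here.

Rigorous work on the EE of excited states of the XXZ chain has concentrated on energies that stay bounded as the length $L$ grows. In the ferromagnetic Ising phase, Beaud and Warzel \cite{BW} proved a logarithmic upper bound for droplet states. Abdul-Rahman, Fischbacher and Stolz \cite{ARFS} extended it to every bounded energy interval, and Fischbacher and Ogunkoya \cite{FO} to higher spins. Fischbacher and Schulte \cite{FS} obtained a logarithmic lower bound. The localization results of Elgart and Klein \cite{EK1,EK2} for the random chain also concern bounded energies.

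At positive energy density, volume laws are known for models that reduce to free fermions \cite{AFC,VHBR}. For general translation invariant chains, Keating, Linden and Wells \cite{KLW} showed that the mean purity of $\ell$ consecutive spins is at most $2^{-\ell}+2^\ell/L$. This gives a lower bound on the EE of order $\log L$, but no more. In the other direction, Huang \cite{Huang} showed that the mean EE of a macroscopic subchain falls short of $\ell\log2$ by at least a constant. There are also specially constructed states with extensive EE, see e.g.\ \cite{CY,ZAK}. For typical eigenstates of the interacting XXZ chain, the evidence has been numerical. It indicates a volume law whose coefficient is strictly smaller than that of a random state \cite{LMVR,SKVR}, and this deficit was proposed in \cite{LMVR} as a signature of integrability.

We prove both the volume law and the deficit. Let $\{\psi_n\}$ be an orthonormal basis of Bethe states, by which we mean joint eigenvectors of the Hamiltonian, the magnetization and the transfer matrices. Let $p_n$ be their Gibbs weights at any nonzero temperature, let $\EE_\ell$ be the EE of $\ell$ consecutive spins, and fix $f\in(0,1/2]$. Theorem \ref{thm:main} says that, except for a set of $n$ of total weight at most $e^{-cL}$,
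\begin{align*}
\EE_\ell(\psi_n)&\geq c\,\ell&&\text{for all }\ell\leq L/2,\\
\EE_\ell(\psi_n)&\leq \frac{\ell}{L}\log\frac1{p_n}-cL&&\text{for all }fL\leq\ell\leq L/2.
\end{align*}
At infinite temperature, the second bound reads $\ell\log2-cL$. To our knowledge, this is the first proof of a volume law for typical eigenstates of a translation invariant, finite-range spin chain that does not reduce to free particles.

The proof uses the Yang--Baxter equation, but neither the Bethe equations nor the string hypothesis. It has four parts. (i) On each side of a cut, we construct of order $L$ operators that behave, in operator norm, like fermionic modes. (ii) If a positive fraction of these modes is correlated with another system, then the mutual information with that system is of order $L$. (iii) For each mode there is a conserved charge containing a term which moves this mode across the cut. An eigenvector of the charge either carries such correlations or is almost annihilated by this term. (iv) At nonzero temperature, the second alternative is exponentially unlikely.

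The charges are essentially the quasilocal charges of Ilievski, Medenjak and Prosen \cite{IMP,IMPZ} with auxiliary spin $1/2$. We need them at a distance of order $1/L$ from the boundary of their strip of quasilocality, and in operator norm instead of Hilbert--Schmidt norm. The relations satisfied by the modes are a lattice variant of the Zamolodchikov--Faddeev algebra \cite{ZZ}, and we derive them by the fusion procedure of \cite{KRS}. The use of successive measurements and the chain rule in (ii) follows an idea of Brand\~ao and Harrow \cite{BH}.

The paper is organized as follows.

In Section \ref{sec:2}, we introduce the model and recall some facts about entropy. We then define the modes on a half-line, derive their exchange relations (Prop.\ \ref{prop:exchange}) and collect the resulting norm estimates (Lemma \ref{lemma:modes}).

Section \ref{sec:3} contains parts (ii)--(iv) (Props.\ \ref{prop:info}, \ref{prop:split} and \ref{prop:thermal}). Together they show that two adjacent macroscopic intervals have extensive mutual information (Prop.\ \ref{prop:MI}), which implies both bounds (Thm.\ \ref{thm:main}). Computations with the $R$-matrix are in Appendix \ref{app:a}. In Appendix \ref{app:b}, we show that for prime $L$ and transcendental $\Delta$, every eigenvector with definite magnetization and nonzero momentum is a Bethe state.

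\section{The model and its fermionic modes}\label{sec:2}

For $\Delta>0$, we consider the Hamiltonian
\begin{equation}
H=\sum_{x\in\Z/L\Z}h_{x,x+1},\qquad
h_{x,x+1}=\frac14-S_x^3S_{x+1}^3-\frac1\Delta\left(S^1_xS^1_{x+1}+S^2_xS^2_{x+1}\right)
\end{equation}
on $(\C^2)^{\otimes L}$. Here $S^i=\sigma^i/2$, where $\sigma^i$ are the Pauli matrices. We write $\up,\dn$ for the standard basis of $\C^2$, and set $\sigma^\pm=(\sigma^1\pm i\sigma^2)/2$ and $S^3_{\rm tot}=\sum_xS_x^3$.

\subsection{Transfer matrices and Bethe bases}
Write $\Delta=\cosh\gamma$ with $\gamma\in(0,\infty)$ or $\gamma\in i(0,\pi/2)$, and let $[u]=\sinh(\gamma u)/\sinh\gamma$. For $\Delta=1$, let $[u]=u$. The function $[u]$ is entire, odd and real on $\R$. It satisfies $[1]=1$ and $[2]=2\Delta$. Denoting its derivative by $[u]'$, we put
\[
\kappa:=4/[0]'>0.
\]
On $\C^2\otimes\C^2$, let $P$ be the flip of the factors, let $s=\up\dn-\dn\up$, and let
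\[
R(u)=\begin{pmatrix}[u+1]&0&0&0\\0&[u]&1&0\\0&1&[u]&0\\0&0&0&[u+1]\end{pmatrix},\qquad \check R(u)=PR(u).
\]
Then
\begin{equation}\label{eq:Rfacts}
\check R(0)=1,\quad \check R(-1)=|s\rangle\langle s|,\quad \check R(u)\check R(-u)=[1+u][1-u],\quad h=\frac12-\frac{\check R'(0)}{2\Delta[0]'}.
\end{equation}
We write $R_x(u)$ for $R(u)$ viewed as a $2\times2$ matrix whose entries act on the spin at $x$. For matrices with operator entries, $\tr$ is the sum of the diagonal entries, and $\otimes$ is the Kronecker product with entries multiplied in the order written. We use the Yang--Baxter equation in the two equivalent forms
\begin{align}
\check R(u-v)\,\big(R_x(u)\otimes R_x(v)\big)&=\big(R_x(v)\otimes R_x(u)\big)\,\check R(u-v),\label{eq:YB1}\\
\check R_{xy}(z)\,R_x(u+z)R_y(u)&=R_x(u)R_y(u+z)\,\check R_{xy}(z),\label{eq:YB2}
\end{align}
where $\check R_{xy}$ acts on the spins at $x$ and $y$.

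The transfer matrices are $t(u)=\tr\big(R_L(u)\cdots R_1(u)\big)$. They commute with each other, with $H$ and with $S^3_{\rm tot}$, and $t(0)$ is the cyclic shift \cite{Baxter}. Taking adjoints of the entries of $R_x(u)$ gives $-\sigma^2R_x(-\bar u-1)\sigma^2$, so that $t(u)^*=(-1)^Lt(-\bar u-1)$. All these operators can therefore be diagonalized in one orthonormal basis.

\begin{defn}
A \emph{Bethe basis} is any orthonormal basis $\{\psi_n\}_{n=1}^{2^L}$ of joint eigenvectors of $H$, $S^3_{\rm tot}$ and all $t(u)$.
\end{defn}

Fix $\beta,\theta\in\R$ and define
\begin{equation}
G=\beta H+\theta S^3_{\rm tot},\qquad \mathcal Z=\Tr e^{-G},\qquad\omega=e^{-G}/\mathcal Z,\qquad p_n=\langle\psi_n,\omega\psi_n\rangle.
\end{equation}
Positive constants $C,c$ may change from line to line. Unless stated otherwise, they depend only on $\Delta,\beta,\theta$. The notation $O(\cdot)$ refers to the operator norm.

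\subsection{Entanglement entropy}
For a density matrix $\rho$, we write $\rho(X)=\Tr(\rho X)$, $\mathcal S(\rho)=-\Tr\rho\log\rho$, and $\rho_\Lambda$ for the reduced state on a set $\Lambda$ of sites. The mutual information and the relative entropy are
\[
I_\rho(A:B)=\mathcal S(\rho_A)+\mathcal S(\rho_B)-\mathcal S(\rho_{A\cup B}),\qquad D(\rho\|\rho')=\Tr\rho(\log\rho-\log\rho').
\]
For a unit vector $\psi$ and $\rho=|\psi\rangle\langle\psi|$, we write $I_\psi=I_\rho$ and define the EE by $\EE_\ell(\psi)=\mathcal S(\rho_{[1,\ell]})$.

If $\Lambda$ is a proper subinterval of the ring or a finite interval in $\Z$, let $G_\Lambda$ be the sum of the terms of $G$ supported in $\Lambda$. Let $\omega^\Lambda=e^{-G_\Lambda}/\mathcal Z_\Lambda$ be the corresponding Gibbs state on $\Lambda$. The first part of the next lemma is the argument of \cite{WVHC}.

\begin{lemma}\label{lemma:entropy}
For every state $\rho$ on the ring and every proper subinterval $\Lambda$,
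\begin{equation}\label{eq:WVHC}
I_\rho(\Lambda:\Lambda^c)+D(\rho_\Lambda\|\omega^\Lambda)\leq D(\rho\|\omega)+C.
\end{equation}
Moreover, every vector of a Bethe basis satisfies
\begin{equation}\label{eq:trivial}
\EE_\ell(\psi_n)\leq\frac\ell L\log\frac1{p_n}+C.
\end{equation}
\end{lemma}

\begin{proof}
Since $\|G-G_\Lambda-G_{\Lambda^c}\|\leq C$, we have $D(\rho\|\omega^\Lambda\otimes\omega^{\Lambda^c})\leq D(\rho\|\omega)+C$. The left side equals $I_\rho(\Lambda:\Lambda^c)+D(\rho_\Lambda\|\omega^\Lambda)+D(\rho_{\Lambda^c}\|\omega^{\Lambda^c})$, which gives \eqref{eq:WVHC}.

Now let $\rho=|\psi_n\rangle\langle\psi_n|$ and $|\Lambda|=\ell$. Positivity of the relative entropy gives $\mathcal S(\rho_\Lambda)\leq\rho(G_\Lambda)+\log\mathcal Z_\Lambda$. As $\rho$ is translation invariant, $\rho(G_\Lambda)=\frac\ell L\rho(G)+O(1)$. As a function of the length, $\log\mathcal Z_\Lambda$ is additive up to a bounded error, and hence linear up to a bounded error. Thus $\log\mathcal Z_\Lambda=\frac\ell L\log\mathcal Z+O(1)$. Finally, $\rho(G)+\log\mathcal Z=\log(1/p_n)$.
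\end{proof}

\subsection{Fusion}
Abbreviate $w_\pm=[u\pm1]$, $w_0=[u]$ and $g=\sqrt{2\Delta}$, and write $\dg(p,q)$ for the diagonal $2\times2$ matrix with entries $p,q$. We use the basis
\[
f_+=\up\up,\qquad f_0=(\up\dn+\dn\up)/g,\qquad f_-=\dn\dn,\qquad s
\]
of $\C^2\otimes\C^2$. The span $\mathcal W$ of $f_+,f_0,f_-$ is given the inner product in which these three vectors are orthonormal. Indices $\mu,\nu$ run over $\{+,0,-\}$. Define
\[
\bL_x(u)=\frac{R_x(u-1)\otimes R_x(u)}{w_-w_+},\qquad \bD_x(u)=\frac{R_x(u-1)\otimes R_x'(u)}{w_-w_+}.
\]
Let $\Gamma$ be the involution of $\mathcal W$ with $\Gamma f_0=f_0$ and $\Gamma f_\pm=-f_\mp$. The superscript $T$ transposes a matrix together with its entries. We parametrize points near $1/2$ by
\[
u=\tfrac12-\eta+i\lambda .
\]
The following lemma is proved in Appendix \ref{app:a1}.

\begin{lemma}\label{lemma:fusion}
With respect to $\mathcal W\oplus\C s$, we have
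\begin{equation}\label{eq:blocks}
\bL(u)=\begin{pmatrix}V(u)&\varphi(u)\\0&1\end{pmatrix},\qquad
\bD(u)=\begin{pmatrix}*&*\\ \kappa^{-1}\varphi(u)^T&d(u)\end{pmatrix},
\end{equation}
where $d(u)$ is a scalar and
\begin{equation}\label{eq:Vphi}
\begin{aligned}
V(u)&=\frac{w_0}{w_-w_+}\begin{pmatrix}\dg(w_+,w_-)&g\sigma^-&0\\ g\sigma^+&w_0&g\sigma^-\\0&g\sigma^+&\dg(w_-,w_+)\end{pmatrix},\\
\varphi(u)&=\frac1{w_-w_+}\begin{pmatrix}(w_--w_+)\sigma^-\\ g\sigma^3\\(w_+-w_-)\sigma^+\end{pmatrix}.
\end{aligned}
\end{equation}
Moreover:
\begin{enumerate}
\item[(a)] $V(u)^T=V(u)$ and $V(u)\varphi(1-u)=\varphi(u)$.
\item[(b)] Taking adjoints of all entries turns $V(u)$ into $\Gamma V(-\bar u)\Gamma$, and $\varphi(u)$ into $\Gamma\varphi(-\bar u)$.
\item[(c)] There are $r\in(0,1/2)$ and $c_1>0$ such that $\bL$ and $\bD$ are analytic near the square $|\eta|,|\lambda|\leq4r$. In this square, $V(u)$ is unitary for $\eta=0$, and $\|V(u)\|\leq e^{-c_1\eta}$ for $\eta\geq0$.
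\end{enumerate}
\end{lemma}

Let $\U=\{u:0<\eta\leq4r,\ |\lambda|\leq4r\}$. We will decrease $r$ a finite number of times. For an interval $\Lambda=[x_0,x_1]$, we put $V_\Lambda=V_{x_1}\cdots V_{x_0}$ and
\begin{equation}\label{eq:PhiPsiQ}
\begin{gathered}
\Phi_\Lambda=\sum_{y\in\Lambda}V_{x_1}\cdots V_{y+1}\varphi_y,\qquad
\Psi_\Lambda=\sum_{x\in\Lambda}\varphi_x^TV_{x-1}\cdots V_{x_0},\\
Q_\Lambda=\sum_{x,y\in\Lambda,\ y<x}\varphi_x^TV_{x-1}\cdots V_{y+1}\varphi_y,
\end{gathered}
\end{equation}
all as functions of $u$. Thus $\Phi_\Lambda$ is a column of three operators, $\Psi_\Lambda$ is a row, and
\begin{equation}\label{eq:product}
\bL_{x_1}\cdots\bL_{x_0}=\begin{pmatrix}V_\Lambda&\Phi_\Lambda\\0&1\end{pmatrix}.
\end{equation}
For a column $X$ with components $X^\mu$, the adjoint $X^*$ is a row, so that $X^*X'=\sum_\mu (X^\mu)^*X'^\mu$.

By (c), the series $\Phi(u):=\Phi_{(-\infty,0]}(u)$ converges in norm for $u\in\U$. Its components belong to the quasi-local algebra of the half-line. By (b), the series also converges at $-\bar u$, and
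\begin{equation}\label{eq:adjoint}
\Phi^\mu(u)^*=\big(\Gamma\Phi(-\bar u)\big)^\mu .
\end{equation}

\subsection{Exchange relations}
On $(\C^2)^{\otimes4}$, define
\begin{equation}\label{eq:defS}
\bS(z)=\frac{\check R_{23}(z-1)\check R_{12}(z)\check R_{34}(z)\check R_{23}(z+1)}{[z-1][z][z+1][z+2]}.
\end{equation}
Four applications of \eqref{eq:YB1} give
\begin{equation}\label{eq:SLL}
\bS(v-u)\big(\bL_x(v)\otimes\bL_x(u)\big)=\big(\bL_x(u)\otimes\bL_x(v)\big)\bS(v-u).
\end{equation}
Let $\Omega=\sum_{\mu,\nu}\Gamma_{\mu\nu}f_\mu\otimes f_\nu$. The next lemma is proved in Appendix \ref{app:a2}. Upper indices label rows.

\begin{lemma}\label{lemma:S}
We have $\langle s\otimes s|\bS(z)=\langle s\otimes s|$. The function $\bS(z)$ is analytic near $z=0$, and
\[
\bS(z)-\frac{|\Omega\rangle\langle s\otimes s|}{[0]'(z+1)}
\]
is analytic near $z=-1$. The subspace $\mathcal W\otimes\mathcal W$ is invariant. The restriction $\sS(z)$ of $\bS(z)$ to it commutes with the flip of the two factors and satisfies
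\begin{equation}\label{eq:Sfacts}
\sS(0)=-1,\qquad\sS(z)\sS(-z)=1,\qquad
\sum_{\mu_1,\nu_1}\Gamma_{\nu\nu_1}\,\sS(-z-1)^{\mu\nu_1}_{\mu_1\nu'}\,\Gamma_{\mu_1\mu'}=\sS(z)^{\mu\mu'}_{\nu\nu'}.
\end{equation}
\end{lemma}

\begin{prop}\label{prop:exchange}
If $r$ is small enough, then for all $u,v\in\U$,
\begin{align}
\Phi^\mu(u)\Phi^\nu(v)&=\sum_{\mu',\nu'}\sS(v-u)^{\mu\nu}_{\mu'\nu'}\,\Phi^{\mu'}(v)\Phi^{\nu'}(u)+\mathcal R_1^{\mu\nu},\label{eq:ex1}\\
\Phi^\mu(u)\Phi^\nu(v)^*&=\sum_{\mu',\nu'}\sS(u+\bar v-1)^{\mu\mu'}_{\nu\nu'}\,\Phi^{\mu'}(v)^*\Phi^{\nu'}(u)+\frac{\kappa\,\delta_{\mu\nu}}{1-u-\bar v}+\mathcal R_2^{\mu\nu}.\label{eq:ex2}
\end{align}
Here $\mathcal R_1^{\mu\nu}$ is a linear combination of the operators $1$, $\Phi^{\mu'}(u)$, $\Phi^{\mu'}(v)$, and $\mathcal R^{\mu\nu}_2$ is a linear combination of $1$, $\Phi^{\mu'}(u)$, $\Phi^{\mu'}(v)^*$. The coefficients are functions of $z=v-u$ and $z=u+\bar v-1$, respectively, which are analytic near the disc $|z|\leq12r$.
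\end{prop}

\begin{proof}
For $u$ in $\U$ or in $-\overline\U$, put $Z(u)=\Phi(u)+s$. By \eqref{eq:product} and Lemma \ref{lemma:fusion}(b),(c), the products $\bL_0(u)\bL_{-1}(u)\cdots\bL_{-N}(u)$ converge in norm to $\frac12Z(u)\langle s|$. Since operators on different sites commute, \eqref{eq:SLL} holds for these products. We let $N\to\infty$, apply both sides to $s\otimes s$ and use $\langle s\otimes s|\bS=\langle s\otimes s|$. This gives
\begin{equation}\label{eq:ZZ}
Z(u)\otimes Z(v)=\bS(v-u)\,Z(v)\otimes Z(u).
\end{equation}
For $u,v\in\U$, the $f_\mu\otimes f_\nu$ component of \eqref{eq:ZZ} is \eqref{eq:ex1}.

Next we replace $v$ by $-\bar v$, so that the argument of $\bS$ is close to $-1$. Since $\langle s|Z=2$, the polar part of $\bS$ contributes $\kappa\Omega/(1-u-\bar v)$. It vanishes on $\mathcal W\otimes\mathcal W$. Now \eqref{eq:ex2} follows from \eqref{eq:adjoint} and the last identity in \eqref{eq:Sfacts}.
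\end{proof}

\begin{cor}\label{cor:norm}
If $r$ is small enough, then for all $u\in\U$ and all finite intervals $\Lambda$, the norms of $\Phi(u)$, $\Phi_\Lambda(u)$ and $\Psi_\Lambda(u)$ are at most $C\eta^{-1/2}$.
\end{cor}

\begin{proof}
We take $v=u$ and $\nu=\mu$ in \eqref{eq:ex2} and use $\sS(-2\eta)=-1+O(\eta)$ to get
\[
\Phi^\mu(\Phi^\mu)^*+\Phi^*\Phi=\frac\kappa{2\eta}+O\big(\eta\|\Phi\|^2+\|\Phi\|+1\big).
\]
The left side has norm at least $\|\Phi\|^2$, which proves the bound for $\Phi$. Up to a translation, $\Phi_\Lambda$ is the difference of $\Phi$ and $V_\Lambda$ times a translate of $\Phi$. Finally, $\Psi_\Lambda(u)^*$ is the mirror image of $\Phi_\Lambda(\bar u)$.
\end{proof}

\subsection{Norm estimates for the modes}
Given a small $\eta>0$, we define
\begin{equation}\label{eq:modes}
m=\lfloor r/\eta\rfloor,\qquad u_j=\tfrac12-\eta+ij\eta,\qquad a_j=(2\eta/\kappa)^{1/2}\,\Phi(u_j),\qquad j=1,\dots,m.
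\end{equation}
To obtain summable commutators, we also need a modified version. For an integer $K\geq2$ with $K\eta\leq r$, let
\[
\ta_j=a_j-(2\eta/\kappa)^{1/2}\,\Phi\big(\tfrac12-K\eta+ij\eta\big),\qquad E_{jk}=\ta_j^*\ta_k .
\]
Constants which may depend on $K$ are denoted by $C_K$.

\begin{lemma}\label{lemma:modes}
For every $K\geq2$, the following holds if $\eta$ is small enough.
\begin{enumerate}
\item[(i)] $\|a_j\|\leq C$ and $\|a_j-\ta_j\|\leq CK^{-1/2}$.
\item[(ii)] $a_j^\mu a_j^\nu=O(\eta^{1/2})$ and $a_j^\mu(a_j^\nu)^*=\delta_{\mu\nu}(1-a_j^*a_j)+O(\eta^{1/2})$.
\item[(iii)] If $\JJ$ consists of $K$ consecutive indices and $\zeta_j\in\C$, then
\[
\Big\|\sum_{j\in\JJ}\zeta_j\ta_j\Big\|^2\leq C\log K\sum_{j\in\JJ}|\zeta_j|^2 .
\]
\item[(iv)] If $|j-k|<K$, then $\|[E_{jk},\ta_l^\mu]\|\leq C_K\big(\eta+(1+|j-l|)^{-3}\big)$ for all $l$. The same holds with $(\ta_l^\mu)^*$ in place of $\ta_l^\mu$.
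\item[(v)] $\|[G_\Lambda,\ta_j^\mu]\|\leq C$ for every finite interval $\Lambda\subset\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is Corollary \ref{cor:norm}. Part (ii) follows from Proposition \ref{prop:exchange} with $u=v=u_j$ and from $\sS(0)=-1$.

(iii) For $j,k\in\JJ$, \eqref{eq:ex2} gives
\[
a_j^\mu(a_k^\mu)^*+a_k^*a_j=\frac2{2-i(j-k)}+O\big(K\eta+\eta^{1/2}\big).
\]
For small $\eta$, the norms of the right sides have row and column sums at most $C\log K$. We multiply by $\zeta_j\bar\zeta_k$ and sum. With $X=\sum\zeta_ja_j$, the left side becomes $X^\mu(X^\mu)^*+X^*X$, which proves the bound for $X$. By (i), $\|\sum\zeta_j(a_j-\ta_j)\|^2\leq C\sum|\zeta_j|^2$.

(iv) We write \eqref{eq:ex1} and \eqref{eq:ex2} at four pairs $(u,v)$ with fixed imaginary parts and $\Re u,\Re v\in\{\frac12-\eta,\frac12-K\eta\}$, and form the double difference. In $\sS$ and in the coefficients of $\mathcal R_1,\mathcal R_2$, we first drop the real part of the argument. By Corollary \ref{cor:norm}, this causes an error $O(K)$. Each term of $\mathcal R_1,\mathcal R_2$ is then independent of $\Re u$ or of $\Re v$, and so it cancels. The double difference of $(1-u-\bar v)^{-1}$ is at most $2K^2\eta^2\max|1-u-\bar v|^{-3}$. After multiplication by $2\eta/\kappa$, we obtain with $z=i(l-j)\eta$
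\begin{align*}
\ta_l^\mu(\ta_j^\nu)^*&=\sum_{\mu',\nu'}\sS(z)^{\mu\mu'}_{\nu\nu'}(\ta_j^{\mu'})^*\ta_l^{\nu'}+O\big(K\eta+K^2(1+|j-l|)^{-3}\big),\\
\ta_l^{\nu'}\ta_k^\nu&=\sum_{\mu'',\nu''}\sS(-z)^{\nu\nu'}_{\nu''\mu''}\,\ta_k^{\mu''}\ta_l^{\nu''}+O(K\eta).
\end{align*}
In the second line, we used $|j-k|<K$ and the flip symmetry of $\sS$. We apply these relations in turn to $\ta_l^\mu E_{jk}=\sum_\nu\ta_l^\mu(\ta_j^\nu)^*\ta_k^\nu$. Since $\sS(z)\sS(-z)=1$, the main term is $E_{jk}\ta_l^\mu$. The last assertion follows by taking adjoints.

(v) The bond $\{0,1\}$ contributes at most $C$, so we may assume $\Lambda=[x_0,x_1]\subset(-\infty,0]$. Equation \eqref{eq:YB2} also holds with $\bL_x,\bL_y$ in place of $R_x,R_y$. Its derivative at $z=0$ is Sutherland's identity
\[
[\check R'_{xy}(0),\bL_x\bL_y]=\bL_x\bL_y'-\bL_x'\bL_y .
\]
Also, $[S_x^3,\bL_x]=\bL_x\Sigma-\Sigma\bL_x$, where $\Sigma f_\pm=\pm f_\pm$ and $\Sigma f_0=\Sigma s=0$. By \eqref{eq:Rfacts}, the commutator of $G_\Lambda$ with $\bL_{x_1}\cdots\bL_{x_0}$ therefore telescopes to four terms, each with $\bL'$ or $\Sigma$ at one end. The corresponding terms of $[G_\Lambda,\Phi]$ are fixed multiples of
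\[
V_{[y+1,0]}\big(V_y'\Phi_{(-\infty,y-1]}+\varphi_y'\big)\qquad\text{or}\qquad V_{[y+1,0]}\Sigma\,\Phi_{(-\infty,y]}
\]
for suitable $y$. Their norms are at most $C(\|\Phi\|+1)$.
\end{proof}

Let $b_j$ and $\tb_j$ be the images of $a_j$ and $\ta_j$ under the reflection $x\mapsto1-x$ combined with complex conjugation. They are supported on $[1,\infty)$ and also satisfy Lemma \ref{lemma:modes}. For
\[
A=[1-\ell,0],\qquad B=[1,\ell],
\]
we define $a_{j,A}$ as in \eqref{eq:modes} with $\Phi_A$ in place of $\Phi$, and we let $b_{j,B}$ be its image. The operators which move a mode across the cut are
\begin{equation}\label{eq:Y}
\widehat Y_j=b_j^*a_j,\qquad Y_j=b_{j,B}^*\,a_{j,A}=\frac{2\eta}\kappa\Psi_B(u_j)\Phi_A(u_j).
\end{equation}
Lemmas \ref{lemma:fusion}(c) and \ref{lemma:modes}(ii) give
\begin{equation}\label{eq:Ybounds}
\|Y_j-\widehat Y_j\|\leq Ce^{-c_1\eta\ell},\qquad\|\widehat Y_j^2\|\leq C\eta^{1/2}.
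\end{equation}

\begin{remark}\label{rem:extend}
The spins of $\Z$ outside $A\cup B$ are auxiliary and are not identified with spins of the ring. States are always extended to them by the normalized trace. Since the entries of $\varphi$ are traceless, $a_{j,A}$ is the normalized partial trace of $a_j$ over the auxiliary spins. Each proof below uses finitely many inequalities from Lemma \ref{lemma:modes}. These persist, with slightly larger constants, if the series for $\Phi$ is cut off at a sufficiently distant site. We may therefore take all Hilbert spaces to be finite-dimensional.
\end{remark}

\section{Proof of the volume law}\label{sec:3}

\subsection{Correlations and mutual information}
Many correlations do not by themselves imply a large mutual information, since they could all be caused by a single shared bit. The next proposition shows that this cannot happen for the modes $a_j$.

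\begin{prop}\label{prop:info}
For every $\varepsilon>0$ there is $c(\varepsilon)>0$ such that the following holds for all $\eta\leq\eta_0(\varepsilon)$ and all $\ell$. Let $\rho$ be a joint state of $A=[1-\ell,0]$ and a finite-dimensional system $\KK$, and let $X_j^\mu$ be contractions on $\KK$. Then
\[
\sum_{j=1}^m\sum_\mu\big|\rho\big(a_{j,A}^\mu\otimes X_j^\mu\big)\big|\geq\varepsilon m\qquad\text{implies}\qquad I_\rho(A:\KK)\geq c(\varepsilon)\,m .
\]
The same holds for $B$ and the operators $b_{j,B}$.
\end{prop}

\begin{proof}
By symmetry, it suffices to treat $A$. We extend $\rho$ as in Remark \ref{rem:extend}. This does not change the mutual information, and it allows us to replace $a_{j,A}$ by $a_j$. Choose $\mu$ for which the sum over $j$ is at least $\varepsilon m/3$. Let $X_j$ be $X_j^\mu$ multiplied by a phase such that $\rho(a_j^\mu\otimes X_j)\geq0$.

\emph{Step 1: Good blocks.} Put $\varepsilon_1=\varepsilon/8$. With the constant $C$ of Lemma \ref{lemma:modes}, fix $K$ so large that
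\[
CK^{-1/2}\leq\varepsilon/12,\qquad CK\log K\leq\varepsilon_1^2K^2/4 .
\]
Then $|\sum_j\rho(\ta_j^\mu\otimes X_j)|\geq\varepsilon m/4$. We divide $\{1,\dots,m\}$ into blocks $\JJ$ of $K$ consecutive indices and a remainder of fewer than $K$ indices. Let $T_\JJ^\nu=\sum_{j\in\JJ}\ta_j^\nu\otimes X_j$, and call $\JJ$ good if $|\rho(T^\mu_\JJ)|\geq\varepsilon_1K$. Since $\|T_\JJ^\mu\|\leq CK$, there are at least $c\varepsilon m/K$ good blocks when $m$ is large. For a good block, the operator
\[
W_\JJ=\sum_\nu(T_\JJ^\nu)^*T_\JJ^\nu=\sum_{j,k\in\JJ}E_{jk}\otimes X_j^*X_k
\]
satisfies $\rho(W_\JJ)\geq\varepsilon_1^2K^2$.

Let $\rho'$ be any state. The $K\times K$ matrices $(\rho'(E_{jk}))$ and $(\rho'(X_j^*X_k))$ are positive semidefinite. The first has norm at most $C\log K$ by Lemma \ref{lemma:modes}(iii), and the second has trace at most $K$. Hence
\begin{equation}\label{eq:witness}
\operatorname{Cov}_\JJ(\rho'):=\sum_{j,k\in\JJ}\big|\rho'(E_{jk}\otimes X_j^*X_k)-\rho'(E_{jk})\rho'(X_j^*X_k)\big|\geq\rho'(W_\JJ)-\frac{\varepsilon_1^2K^2}4 .
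\end{equation}

\emph{Step 2: One measurement.} Let $C_0$ be a constant with $\|E_{jk}\|\leq C_0/2$ for all $j,k$. Given $\JJ$, let $O_1,\dots,O_{2K^2}$ be the real and imaginary parts of the operators $E_{jk}/C_0$ with $j,k\in\JJ$. We consider the measurement with outcomes $(q,\pm)$ and Kraus operators
\[
M_{q,\pm}=\frac{(1\pm O_q)^{1/2}}{2K}.
\]
Suppose it is performed in the state $\rho'$. The trace norm distance between the joint state of the outcome and $\KK$ and the product of its marginals is
\begin{equation}\label{eq:distance}
\frac1{2K^2}\sum_q\big\|\Tr_{\KK^c}(\rho'O_q)-\rho'(O_q)\rho'_\KK\big\|_1\geq\frac{\operatorname{Cov}_\JJ(\rho')}{2C_0K^2},
\end{equation}
where $\Tr_{\KK^c}$ is the partial trace over everything except $\KK$. The inequality follows by testing against the contractions $X_j^*X_k$.

If the outcome is ignored, the measurement acts on observables by the contraction $\mathcal M(W)=\sum_{q,\pm}M_{q,\pm}WM_{q,\pm}$. Since $\|O_q\|\leq1/2$, the power series of the square root gives $\|[(1\pm O_q)^{1/2},W]\|\leq\|[O_q,W]\|$. Therefore
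\begin{equation}\label{eq:disturb}
\|\mathcal M(W)-W\|\leq2\max_q\|[O_q,W]\| .
\end{equation}

\emph{Step 3: Successive measurements.} For an integer $D\geq2$, we keep every $D$-th good block. For large $m$, this gives blocks $\JJ_1,\dots,\JJ_N$ with
\[
\frac{c\varepsilon m}{KD}\leq N\leq\frac mD,\qquad\operatorname{dist}(\JJ_i,\JJ_{i'})\geq D|i-i'| .
\]
Let $\mathcal M_i$ be the map belonging to $\JJ_i$. By \eqref{eq:disturb}, Lemma \ref{lemma:modes}(iv) and $m\eta\leq r$,
\[
\big\|\mathcal M_1\circ\cdots\circ\mathcal M_{i-1}(W_{\JJ_i})-W_{\JJ_i}\big\|\leq\sum_{i'<i}\|\mathcal M_{i'}(W_{\JJ_i})-W_{\JJ_i}\|\leq C_K(N\eta+D^{-3})\leq\frac{C_K}D .
\]
We fix $D$ so that this is at most $\varepsilon_1^2K^2/4$.

Now we perform the $N$ measurements in order, with outcomes $\xi_1,\dots,\xi_N$. Let $\rho_i$ be the random state after the first $i-1$ measurements, conditioned on their outcomes. The last estimate shows that the mean of $\rho_i(W_{\JJ_i})$ is at least $3\varepsilon_1^2K^2/4$. By \eqref{eq:witness}, the mean of $\operatorname{Cov}_{\JJ_i}(\rho_i)$ is at least $\varepsilon_1^2K^2/2$. From \eqref{eq:distance} and the inequalities of Pinsker and Jensen, we get
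\[
I(\xi_i:\KK\,|\,\xi_1,\dots,\xi_{i-1})\geq\frac12\Big(\frac{\varepsilon_1^2}{4C_0}\Big)^2 .
\]
The measurements do not act on $\KK$. The data processing inequality and the chain rule thus give $I_\rho(A:\KK)\geq I(\xi_1,\dots,\xi_N:\KK)\geq c\varepsilon^4N$.
\end{proof}

\subsection{Splitting the conserved charges}
In this subsection we fix $f\in(0,1/3]$, put $\ell=\lfloor fL\rfloor$, and regard $A=[1-\ell,0]$ and $B=[1,\ell]$ as adjacent intervals of the ring. Constants may depend on $f$.

\begin{lemma}\label{lemma:ReQ}
For all $u\in\U$ and all finite intervals $\Lambda$, we have $\|\Re Q_\Lambda(u)\|\leq C(|\Lambda|+\eta^{-1})$.
\end{lemma}

\begin{proof}
Let $\Lambda=[x_0,x_1]$ and write $\Phi_x=\Phi_{[x_0,x]}$, with $\Phi_{x_0-1}=0$. Then $Q_\Lambda=\sum_{x\in\Lambda}\varphi_x^T\Phi_{x-1}$. From $\Phi_x=V_x\Phi_{x-1}+\varphi_x$, we get
\[
\Phi_x^*\Phi_x-\Phi_{x-1}^*\Phi_{x-1}=\Phi_{x-1}^*(V_x^*V_x-1)\Phi_{x-1}+\varphi_x^*\varphi_x+2\Re\big(\varphi_x^*V_x\Phi_{x-1}\big).
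\]
By Lemma \ref{lemma:fusion}(c), $V^*V-1=O(\eta)$. Since $\bar u=1-u-2\eta$, Lemma \ref{lemma:fusion}(a) gives
\[
\varphi(u)^*V(u)=\big(V(u)\varphi(\bar u)\big)^T=\varphi(u)^T+O(\eta).
\]
By Corollary \ref{cor:norm}, the right side of the first identity is therefore $2\Re(\varphi_x^T\Phi_{x-1})+O(1)$. It remains to sum over $x$.
\end{proof}

\begin{prop}\label{prop:split}
There are $M_0,C,c_2>0$ with the following property. Let $M\geq M_0$, let $L$ be sufficiently large depending on $M$, and put $\eta=M/L$. Then for $j=1,\dots,m$ there are operators $N_j,P_j,P_j'$ of norm at most $CM$ such that $N_j$ is diagonal in every Bethe basis, $P_j$ acts only on $A^c$, $P_j'$ acts only on $B^c$, and
\begin{equation}\label{eq:split}
\|N_j-P_j-P_j'-Y_j-Y_j^*\|\leq CMe^{-c_2M}.
\end{equation}
\end{prop}

\begin{proof}
In the first three steps, $u=\frac12-\eta+i\lambda$ is a variable. Choose $M_0\geq2$ with $3e^{-c_1(M_0-1)}\leq1/2$.

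\emph{Step 1: A rough estimate.} By \eqref{eq:product},
\begin{equation}\label{eq:inversion}
\frac{t(u-1)t(u)}{(w_-w_+)^L}=1+\tr V_{[1,L]}(u),\qquad\|\tr V_{[1,L]}(u)\|\leq3\|V(u)\|^L .
\end{equation}
In particular, $t(u)$ is invertible for $u\in\U$ with $\eta\geq(M_0-1)/L$. Cyclicity of the trace and \eqref{eq:blocks} give, with sites taken modulo $L$,
\begin{align*}
\frac{t(u-1)t'(u)}{(w_-w_+)^L}&=\sum_{x=1}^L\tr\big(\bD_x\bL_{x-1}\cdots\bL_{x-L+1}\big)\\
&=Ld(u)+\frac1\kappa\sum_{x=1}^L\ \sum_{y=x-L+1}^{x-1}\varphi_x^TV_{x-1}\cdots V_{y+1}\varphi_y+O\big(Le^{-c_1\eta L}\big).
\end{align*}
In the double sum, the terms with $y\geq1$ add up to $Q_{[1,L]}$. The terms with $1-\ell\leq y\leq0$ and $x\leq\ell$ add up to $\Psi_B\Phi_A$. Every other term contains at least $\ell$ factors $V$. Hence the analytic function
\[
F(u):=\kappa\big(t(u)^{-1}t'(u)-Ld(u)\big)-Q_{[1,L]}(u)-\Psi_B(u)\Phi_A(u)
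\]
satisfies
\begin{equation}\label{eq:rough}
\|F(u)\|\leq CL^2e^{-c_1\eta\ell},\qquad\|F'(u)\|\leq CL^3e^{-c_1\eta\ell}
\end{equation}
for $M_0/L\leq\eta\leq r$ and $|\lambda|\leq2r$. The second bound is Cauchy's estimate on a disc of radius $1/L$. We need to improve these bounds by a factor $L$.

\emph{Step 2: The line $\eta=M_0/L$.} Let $u_*$ lie on this line, with $|\Im u_*|\leq2r$. We claim that
\begin{equation}\label{eq:line}
\|F'(u_*)\|\leq CL^2 .
\end{equation}
On the disc of radius $1/L$ around $u_*$, we have $\|\Psi_B\Phi_A\|\leq CL$ by Corollary \ref{cor:norm}, and $\|\Re Q_{[1,L]}\|\leq CL$ by Lemma \ref{lemma:ReQ}. The derivatives of $\Psi_B\Phi_A$ and $Q_{[1,L]}$ at $u_*$ are therefore $O(L^2)$. For the latter, apply the Borel--Carath\'eodory inequality to $\langle\phi,Q_{[1,L]}(u)\phi\rangle$ for unit vectors $\phi$.

It remains to bound $(\tau'/\tau)'(u_*)$, where $\tau(u)$ is the eigenvalue of $t(u)$ on a vector of a Bethe basis. By \eqref{eq:inversion}, the analytic function $\tau(u-1)\tau(u)/(w_-w_+)^L$ has modulus at least $1/2$ for $|u-u_*|\leq1/L$. In the square of Lemma \ref{lemma:fusion}(c) we have $\|V(u)\|\leq e^{C|\eta|}$. So for $1/L\leq\varrho\leq r$, the same function is bounded by $4e^{CL\varrho}$ on $|u-u_*|\leq2\varrho$. By Jensen's formula, $\tau$ has at most $CL\varrho$ zeros within distance $\varrho$ of $u_*$, and it has none within distance $1/L$.

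The function $e^{L\gamma u}\tau(u)$ is a polynomial of degree at most $L$ in $e^{2\gamma u}$; for $\Delta=1$, $\tau$ is such a polynomial in $u$. Thus $\tau$ is a constant multiple of an exponential times at most $L$ factors $[u-z_i]$. We choose each $z_i$ modulo $i\pi/\gamma$ as close as possible to $u_*$. Then $|[u_*-z_i]|\geq c\min(1,|u_*-z_i|)$. Summing over dyadic values of $\varrho$, we find
\[
\big|(\tau'/\tau)'(u_*)\big|\leq\sum_i\frac{([0]')^2}{|[u_*-z_i]|^2}\leq CL+C\sum_{k\geq0}\frac{L}{2^k/L}\leq CL^2 .
\]
This proves \eqref{eq:line}.

\emph{Step 3: Interpolation.} Fix $|\lambda_0|\leq r$. We apply the maximum principle to
\[
F'(u)\exp\Big(\frac{c_1\ell}2\Big(\tfrac12-u+\big(u-\tfrac12-i\lambda_0\big)^2\Big)\Big)
\]
on the rectangle $M_0/L\leq\eta\leq r$, $|\lambda-\lambda_0|\leq r$. The exponential has modulus $\exp\big(\frac{c_1\ell}2(\eta+\eta^2-(\lambda-\lambda_0)^2)\big)$. The product is $O(L^2)$ on the side $\eta=M_0/L$ by \eqref{eq:line}, and it is $O(L^3e^{-cL})$ on the other three sides by \eqref{eq:rough}. Hence
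\[
\big\|F'\big(\tfrac12-\eta+i\lambda_0\big)\big\|\leq CL^2e^{-c_1\eta\ell/2}.
\]
We integrate this over $M/L\leq\eta\leq r$ and use \eqref{eq:rough} at $\eta=r$. With $c_2=c_1f/4$ and $L$ large, we obtain
\begin{equation}\label{eq:Fbound}
\|F(u_j)\|\leq CLe^{-c_2M}.
\end{equation}

\emph{Step 4: Conclusion.} Now let $\eta=M/L$ and evaluate all functions at $u_j$. Writing $A=[L-\ell+1,L]$, we have
\[
Q_{[1,L]}=Q_{[1,L-\ell]}+\big(Q_{[\ell+1,L]}-Q_{[\ell+1,L-\ell]}\big)+\Psi_AV_{[\ell+1,L-\ell]}\Phi_B .
\]
The last term is $O(\eta^{-1}e^{-c_1\eta\ell})$, because $L-2\ell\geq\ell$. We set
\[
N_j=4\eta\Re\big(t^{-1}t'-Ld\big),\quad P_j=\frac{4\eta}\kappa\Re Q_{[1,L-\ell]},\quad P_j'=\frac{4\eta}\kappa\Re\big(Q_{[\ell+1,L]}-Q_{[\ell+1,L-\ell]}\big).
\]
Then \eqref{eq:split} follows from \eqref{eq:Fbound} and \eqref{eq:Y}. Lemma \ref{lemma:ReQ} bounds $P_j$ and $P_j'$, and \eqref{eq:split} then bounds $N_j$.
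\end{proof}

\subsection{A lower bound at nonzero temperature}
Roughly speaking, $\widehat Y_j$ annihilates a state unless the $j$-th mode is occupied on one side of the cut and empty on the other. We show that near equilibrium this happens for a positive fraction of the modes. The tool is an elementary form of the energy--entropy balance inequality, cf.\ \cite[Sec.\ 5.3]{BR}.

\begin{lemma}\label{lemma:KMS}
Let $\varpi=e^{-\widetilde G}/\Tr e^{-\widetilde G}$ for a self-adjoint matrix $\widetilde G$. For every matrix $X$ and every $T>0$,
\[
\varpi(XX^*)\leq e^T\varpi(X^*X)+T^{-2}\|[\widetilde G,X]\|^2 .
\]
\end{lemma}

\begin{proof}
Let $g_k$ be the eigenvalues of $\widetilde G$ and $\varpi_k$ the corresponding weights. In an eigenbasis, $\varpi(XX^*)=\sum_{k,l}\varpi_k|X_{kl}|^2$ and $\varpi(X^*X)=\sum_{k,l}\varpi_l|X_{kl}|^2$. If $|g_k-g_l|\leq T$, then $\varpi_k\leq e^T\varpi_l$. Otherwise, $|X_{kl}|\leq T^{-1}|[\widetilde G,X]_{kl}|$.
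\end{proof}

\begin{prop}\label{prop:thermal}
There are $c_0,C_1,\eta_1>0$, depending only on $\Delta,\beta,\theta$, such that for all $\eta\leq\eta_1$, all $\ell$, and every state $\rho$ on $\Lambda=[1-\ell,\ell]$,
\[
\sum_{j=1}^m\rho\big(\widehat Y_j^*\widehat Y_j\big)\geq c_0m-C_1D(\rho\|\omega^\Lambda).
\]
\end{prop}

\begin{proof}
We use the modified modes, with $K$ to be chosen below and $\eta$ small depending on $K$. Consider the positive operators
\[
\sn_j=\ta_j^*\ta_j,\qquad\bar\sn_j=\frac13\sum_\mu\ta_j^\mu(\ta_j^\mu)^*,\qquad
\sm_j=\tb_j^*\tb_j,\qquad\bar\sm_j=\frac13\sum_\mu\tb_j^\mu(\tb_j^\mu)^* .
\]
The first two commute with the last two. By Lemma \ref{lemma:modes}(i),(ii), the identities
\begin{equation}\label{eq:approx}
\sn_j+\bar\sn_j=1,\qquad\sm_j+\bar\sm_j=1,\qquad\widehat Y_j^*\widehat Y_j=\sn_j(1-\sm_j)=\sn_j\bar\sm_j
\end{equation}
hold up to errors $O(K^{-1/2})$.

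Let $W=\sum_j\sn_j(1-\sm_j)$. By Lemma \ref{lemma:modes}(iv) and $m\eta\leq r$, the commutators of $W$ with all $\ta_l^\mu$ and $\tb_l^\mu$ are bounded by a constant $C_1$, which depends on $K$. Let $\varpi$ be the Gibbs state of $\widetilde G=G_\Lambda+W/C_1$ on the system that includes the auxiliary spins. By the Gibbs variational principle, $\varpi$ minimizes $\rho'\mapsto C_1D(\rho'\|\omega^\Lambda)+\rho'(W)$, where $\omega^\Lambda$ is extended as in Remark \ref{rem:extend}. In particular,
\begin{equation}\label{eq:variational}
\rho(W)\geq\varpi(W)-C_1D(\rho\|\omega^\Lambda).
\end{equation}

By Lemma \ref{lemma:modes}(v) and the choice of $C_1$, the commutators of $\widetilde G$ with $\ta_l^\mu$, $\tb_l^\mu$ and their adjoints are bounded independently of $K$. Fix $j$ and omit it from the notation. We apply Lemma \ref{lemma:KMS} to the three families
\[
X=\ta^\mu(\tb^\nu)^*,\qquad X=\ta^\mu\,\bar\sm,\qquad X=\sn\,(\tb^\nu)^*,
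\]
and sum over the upper indices. In each case $\sum X^*X\leq C\sn\bar\sm$. The sums $\sum XX^*$ are $3\bar\sn\sm$, $3\bar\sn\bar\sm^2$ and $\sn^2\sm$. With $\delta=e^T\varpi(\sn\bar\sm)+T^{-2}$, their expectations in $\varpi$ are therefore at most $C\delta$. The Cauchy--Schwarz inequality then gives $\varpi(\bar\sn\bar\sm)+\varpi(\sn\sm)\leq C\delta^{1/2}$. By \eqref{eq:approx},
\[
1-CK^{-1/2}\leq\varpi\big((\sn+\bar\sn)(\sm+\bar\sm)\big)\leq C(\delta+\delta^{1/2}).
\]
For large $K$, it follows that $\delta\geq c$, with $c$ independent of $K$ and $T$. Taking $T^{-2}=c/2$, we obtain $\varpi(\sn\bar\sm)\geq2c_0$ for some $c_0>0$ independent of $K$. Finally, we fix $K$ so large that the errors from \eqref{eq:approx} amount to at most $c_0$ for each $j$. The claim now follows from \eqref{eq:variational}.
\end{proof}

\subsection{Proof of the main result}
We first combine the three propositions.

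\begin{prop}\label{prop:MI}
Let $f\in(0,1/3]$, and let $A,B$ be adjacent intervals of length $\lfloor fL\rfloor$. There is $c=c(\Delta,\beta,\theta,f)>0$ such that for all large $L$ and every Bethe basis,
\[
\sum_{n:\ I_{\psi_n}(A:B)<cL}p_n\leq e^{-cL}.
\]
\end{prop}

\begin{proof}
Let $\eta=M/L$. We multiply the operator in \eqref{eq:split} by $Y_j^*$ and use \eqref{eq:Ybounds} to bound $(Y_j^*)^2$. This gives
\[
Y_j^*Y_j=Y_j^*N_j-Y_j^*P_j-Y_j^*P_j'+O\big(Me^{-c_2M}+\eta^{1/2}\big).
\]
By \eqref{eq:Ybounds}, $Y_j^*Y_j$ and $\widehat Y_j^*\widehat Y_j$ differ by an error of at most the same order. The constant $c_0$ of Proposition \ref{prop:thermal} does not depend on $M$. We can thus fix $M$ so that, for large $L$, these errors add up to at most $c_0/5$. Then every state $\rho$ on the ring satisfies
\begin{equation}\label{eq:key}
\frac{4c_0}5m-C_1D\big(\rho_{A\cup B}\|\omega^{A\cup B}\big)\leq\sum_{j=1}^m\Big(|\rho(Y_j^*N_j)|+|\rho(Y_j^*P_j)|+|\rho(Y_j^*P_j')|\Big).
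\end{equation}
With respect to the cuts $A|A^c$ and $B|B^c$, respectively, we have
\begin{equation}\label{eq:forms}
(Y_j^*P_j)^*=\sum_\mu a_{j,A}^\mu\otimes\big(b^\mu_{j,B}P_j\big)^*,\qquad
Y_j^*P_j'=\sum_\mu b_{j,B}^\mu\otimes(a_{j,A}^\mu)^*P_j' .
\end{equation}
Let $C_2$, independent of $L$, bound the norms of $N_j$ and of the second factors in \eqref{eq:forms}. Put $\varepsilon=c_0/(5C_2)$ and
\[
\mathcal B=\Big\{n:\ \sum_{j=1}^m|\langle\psi_n,Y_j\psi_n\rangle|<\varepsilon m\Big\},\qquad q=\sum_{n\in\mathcal B}p_n .
\]
If $n\notin\mathcal B$, then \eqref{eq:Y} and Proposition \ref{prop:info} with $\KK=B$ give $I_{\psi_n}(A:B)\geq c(\varepsilon/C)\,m$. Since $m=\lfloor rL/M\rfloor$, it remains to show that $q$ is exponentially small.

Choose $\delta>0$ with $2\delta<c(\varepsilon)$ and $2C_1\delta<c_0/5$, and suppose that $q\geq e^{-\delta m}$. The state
\[
\rho=\frac1q\sum_{n\in\mathcal B}p_n|\psi_n\rangle\langle\psi_n|
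\]
satisfies $D(\rho\|\omega)=\log(1/q)\leq\delta m$. By \eqref{eq:WVHC}, each of $I_\rho(A:A^c)$, $I_\rho(B:B^c)$ and $D(\rho_{A\cup B}\|\omega^{A\cup B})$ is at most $2\delta m$ for large $L$. The left side of \eqref{eq:key} is therefore larger than $3c_0m/5$.

On the other hand, Proposition \ref{prop:info} and \eqref{eq:forms} show that the second and the third term on the right side of \eqref{eq:key} each contribute at most $C_2\varepsilon m=c_0m/5$. Since $\psi_n$ is an eigenvector of $N_j$, we have
\[
|\langle\psi_n,Y_j^*N_j\psi_n\rangle|\leq C_2|\langle\psi_n,Y_j\psi_n\rangle| .
\]
By the definition of $\mathcal B$, the first term also contributes at most $c_0m/5$. This contradiction shows that $q<e^{-\delta m}$.
\end{proof}

\begin{thm}\label{thm:main}
Let $\Delta>0$, $\beta,\theta\in\R$ and $f\in(0,1/2]$. There are $c>0$ and $L_0$ such that for every $L\geq L_0$ and every Bethe basis, the following bounds hold for all $n$ outside a set of total weight $\sum p_n\leq e^{-cL}$:
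\begin{align}
\EE_\ell(\psi_n)&\geq c\min(\ell,L-\ell)&&\text{for all }0\leq\ell\leq L,\label{eq:lower}\\
\EE_\ell(\psi_n)&\leq\frac\ell L\log\frac1{p_n}-cL&&\text{for all }fL\leq\ell\leq L/2.\label{eq:upper}
\end{align}
\end{thm}

\begin{proof}
We apply Proposition \ref{prop:MI} to intervals of length $\ell_0=\lfloor fL/2\rfloor$. Let $n$ be such that $I_{\psi_n}(A:B)\geq cL$, and write $\EE_\ell=\EE_\ell(\psi_n)$. Since $\psi_n$ is an eigenvector of the shift, the entropy of an interval depends only on its length. Thus $2\EE_{\ell_0}\geq cL$. By strong subadditivity, $\ell\mapsto\EE_\ell$ is concave, and $\EE_0=\EE_L=0$. Hence $\EE_\ell\geq\EE_{\ell_0}\min(\ell,L-\ell)/L$, which gives \eqref{eq:lower}.

An interval of length $\ell\geq fL$ is the union of two adjacent intervals of lengths $\ell_1,\ell_2\geq\ell_0$. Mutual information is monotone under inclusion, so $\EE_\ell\leq\EE_{\ell_1}+\EE_{\ell_2}-cL$. Together with \eqref{eq:trivial}, this gives \eqref{eq:upper} after decreasing $c$.
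\end{proof}

The theorem can also be stated in terms of the energy density. Let $e_-$ and $e_+$ be the limits as $L\to\infty$ of the smallest and the largest eigenvalue of $H/L$.

\begin{cor}\label{cor:energy}
For every $e_*\in(e_-,e_+)$ there are $\delta,c>0$ such that the following holds for large $L$. Among the vectors of any Bethe basis with energy in $[(e_*-\delta)L,(e_*+\delta)L]$, all but a fraction $e^{-cL}$ satisfy \eqref{eq:lower}.
\end{cor}

\begin{proof}
Let $\theta=0$. For a finite-range chain, the limit of $L^{-1}\log\mathcal Z$ is a real analytic function of $\beta\in\R$ \cite{Araki}. It is convex, and its derivative tends to $-e_\mp$ as $\beta\to\pm\infty$. Choose $\beta$ at which the derivative is $-e_*$. By the exponential Chebyshev inequality, for each $\delta>0$ the energy window has Gibbs weight at least $1/2$ when $L$ is large. Within the window, the weights $p_n$ differ by factors of at most $e^{2|\beta|\delta L}$. By Theorem \ref{thm:main}, the exceptional fraction is at most $2e^{(2|\beta|\delta-c)L}$. It remains to choose $\delta$ small.
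\end{proof}

\begin{remark}
For $\Delta>1$ we have $e_-=0$. So in the Ising phase, the logarithmic behavior found at bounded energy in \cite{BW,ARFS,FO} gives way to a volume law at arbitrarily small positive energy density.

For $\beta=\theta=0$ we have $p_n=2^{-L}$. For even $L$, the sector $S^3_{\rm tot}=0$ has weight at least $1/(L+1)$. The mean of $\EE_{L/2}$ over this sector, which is the quantity computed in \cite{LMVR}, therefore lies between $cL$ and $\frac L2\log2-cL$.
\end{remark}

\begin{remark}
Negative values of $\beta$ cover the antiferromagnet $-H$. For even $L$, conjugation by $\sigma^3$ on every second site maps $\Delta$ to $-\Delta$, so that every nonzero real anisotropy is covered.

The proof does not determine the coefficient of the volume law. It also relies on integrability, and the corresponding question for the spin-$J$ chains of \cite{FO} with $J\geq1$ remains open.
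\end{remark}

\appendix

\section{Computations with the $R$-matrix}\label{app:a}
We use the elementary identities
\begin{equation}\label{eq:trig}
[u+1]+[u-1]=[2][u],\quad[u]^2-[u+1][u-1]=1,\quad[u+1][u-2]=[u][u-1]-[2].
\end{equation}

\subsection{Proof of Lemma \ref{lemma:fusion}}\label{app:a1}
\begin{proof}
The diagonal entries of $R_x(u)$ are $\dg(w_+,w_0)$ and $\dg(w_0,w_+)$. The upper right entry is $\sigma^-$, and the lower left entry is $\sigma^+$. In the basis $\up\up,\up\dn,\dn\up,\dn\dn$, the matrix $R_x(u-1)\otimes R_x(u)$ is therefore
\[
\begin{pmatrix}
w_0\dg(w_+,w_-)&w_-\sigma^-&w_+\sigma^-&0\\
w_0\sigma^+&\dg(w_0^2,w_-w_+)&\dg(0,1)&w_0\sigma^-\\
w_0\sigma^+&\dg(1,0)&\dg(w_-w_+,w_0^2)&w_0\sigma^-\\
0&w_+\sigma^+&w_-\sigma^+&w_0\dg(w_-,w_+)
\end{pmatrix}.
\]
Applying it to $f_+,f_0,f_-,s$ and using \eqref{eq:trig} gives the formula for $\bL$. The $s$-coordinate of a vector is obtained by applying $\frac12\langle s|$, and
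\[
\langle s|\,R_x(u-1)\otimes R_x'(u)=\big(-w_0'\sigma^+,\ \dg(w_0w_0',w_-w_+'),\ -\dg(w_-w_+',w_0w_0'),\ w_0'\sigma^-\big).
\]
Since $w_0'=\frac12[0]'(w_+-w_-)$ and $w_0w_0'-w_-w_+'=\frac12[0]'g^2$, this gives the last row of $\bD$, with $d=(w_0w_0'+w_-w_+')/(2w_-w_+)$.

On $f_+\otimes\up$ and $f_-\otimes\dn$, the matrix $V(u)$ acts as $w_0/w_-$. On each of the pairs $(f_+\otimes\dn,f_0\otimes\up)$ and $(f_-\otimes\up,f_0\otimes\dn)$, it acts as
\begin{equation}\label{eq:Vblock}
\frac{w_0}{w_-}\cdot\frac1{w_+}\begin{pmatrix}w_-&g\\g&w_0\end{pmatrix}.
\end{equation}

(a) The symmetry is visible in \eqref{eq:Vphi}. In the two pairs of basis vectors, $\varphi(u)\up$ and $-\varphi(u)\dn$ both have the coordinates $(w_--w_+,g)/(w_-w_+)$. At $1-u$, these become $([u-2]-w_0,g)/(w_0[u-2])$. By the last identity in \eqref{eq:trig}, the matrix \eqref{eq:Vblock} maps the latter vector to the former.

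(b) Taking adjoints of the entries replaces $u$ by $\bar u$ and exchanges $\sigma^+$ and $\sigma^-$. The substitution $u\mapsto-u$ sends $(w_-,w_0,w_+)$ to $(-w_+,-w_0,-w_-)$. The claim can now be read off from \eqref{eq:Vphi}.

(c) At $u=1/2$ we have $w_0=-w_->0$ and $w_+=(2\Delta+1)w_0$, so $\bL$ and $\bD$ are analytic nearby. For $\Re u=1/2$ we have $w_-=-\overline{w_0}$ and, by \eqref{eq:trig}, $|w_0|^2+g^2=[u+1][2-u]=|w_+|^2$. Thus $V(u)$ is unitary.

At $u=1/2$ we also have $w_-'=w_0'>0$ and $w_+'=(2\Delta-1)w_0'$. The real symmetric $2\times2$ matrix in \eqref{eq:Vblock} has the eigenvalues $\pm w_+$, and its derivative is $w_0'$ times the identity. Hence $V(1/2)^{-1}V'(1/2)$ is self-adjoint, with eigenvalues
\[
\frac{2w_0'}{w_0}\qquad\text{and}\qquad\frac{2w_0'}{w_0}-\frac{w_+'}{w_+}\pm\frac{w_0'}{w_+}=\frac{w_0'}{w_0}\cdot\frac{2\Delta+3\pm1}{2\Delta+1}.
\]
These are positive. By continuity, $\Re(V^{-1}V')\geq2c_1>0$ near $1/2$. For $v=\frac12+i\lambda$ we have $V(v-\eta)=V(v)\big(1-\eta V(v)^{-1}V'(v)+O(\eta^2)\big)$. This has norm at most $e^{-c_1\eta}$ when $\eta\geq0$ and $|\lambda|$ are small.
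\end{proof}

\subsection{Proof of Lemma \ref{lemma:S}}\label{app:a2}
\begin{proof}
The denominator of \eqref{eq:defS} has simple zeros at $0$ and $-1$. Its derivative at $-1$ is $[2][0]'$. By \eqref{eq:Rfacts}, the numerator equals $\check R_{23}(-1)\check R_{23}(1)=0$ at $z=0$, and it equals $\check R_{23}(-2)|s\otimes s\rangle\langle s\otimes s|$ at $z=-1$. Moreover,
\[
\check R_{23}(-2)\,s\otimes s=(\up\dn+\dn\up)\otimes(\up\dn+\dn\up)-[2](\up\up\dn\dn+\dn\dn\up\up)=[2]\,\Omega .
\]
This proves the statements on analyticity. The identity $\bS(z)\bS(-z)=1$ also follows from \eqref{eq:Rfacts}.

Moving all flips to the left, we can write the numerator of \eqref{eq:defS} as
\[
P_{13}P_{24}\,R_{14}(z-1)R_{24}(z)\,R_{13}(z)R_{23}(z+1).
\]
Thus $\bS(z)=P_{13}P_{24}\,\bL_4(z)\bL_3(z+1)$, where the factors $3$ and $4$ play the role of sites. By \eqref{eq:blocks}, this gives $\langle s\otimes s|\bS(z)=\langle s\otimes s|$. On $\mathcal W\otimes\mathcal W$, it gives
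\[
\bS(z)=\frac{P_{13}P_{24}\,\mathsf R(z)}{[z-1][z+2]},\qquad\mathsf R(z):=[z-1][z+2]\,V_4(z)V_3(z+1).
\]
Write $f_{\mu\nu}=f_\mu\otimes f_\nu$. From \eqref{eq:Vphi} and \eqref{eq:trig}, we find
\begin{align*}
\mathsf R(z)f_{++}&=[z+1][z+2]\,f_{++},\\
\mathsf R(z)f_{+0}&=[z][z+1]\,f_{+0}+[2][z+1]\,f_{0+},\\
\mathsf R(z)f_{0+}&=[z][z+1]\,f_{0+}+[2][z+1]\,f_{+0},\\
\mathsf R(z)f_{+-}&=[z-1][z]\,f_{+-}+[2][z]\,f_{00}+[2]\,f_{-+},\\
\mathsf R(z)f_{00}&=\big([z][z+1]+[2]\big)f_{00}+[2][z]\,(f_{+-}+f_{-+}),
\end{align*}
together with the formulas obtained by exchanging the indices $+$ and $-$. This is the spin-one $R$-matrix of Zamolodchikov and Fateev \cite{ZF}.

The formulas show that $\mathcal W\otimes\mathcal W$ is invariant, that $\mathsf R(z)$ commutes with the flip $P_{13}P_{24}$, and that $\mathsf R(0)=[2]P_{13}P_{24}$. Hence $\sS(0)=-1$. The substitution $z\mapsto-z-1$ exchanges $[z+1][z+2]$ with $[z-1][z]$, and $[z+1]$ with $-[z]$. It preserves $[z][z+1]$ and $[z-1][z+2]$. Comparing entries, we see that $(\Gamma\otimes1)\mathsf R(-z-1)(\Gamma\otimes1)$ is the partial transpose of $\mathsf R(z)$ in the first factor. This is the last identity in \eqref{eq:Sfacts}.
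\end{proof}

\section{Uniqueness of the eigenvectors for prime lengths}\label{app:b}
If $H$ has degenerate eigenvalues, not every eigenbasis is a Bethe basis. The following proposition describes a situation in which Theorem \ref{thm:main} can be stated without reference to transfer matrices. The use of prime lengths is taken from \cite{KLW}.

\begin{prop}
Let $L$ be an odd prime and let $\Delta>0$ be transcendental. Then $H$ has simple spectrum on every joint eigenspace of $S^3_{\rm tot}$ and the shift on which the shift is not the identity. Consequently, for large $L$, in any orthonormal basis of joint eigenvectors of $H$, $S^3_{\rm tot}$ and the shift, all but a fraction $2/L$ of the vectors satisfy \eqref{eq:lower} and \eqref{eq:upper} with $p_n=2^{-L}$.
\end{prop}

\begin{proof}
Let $n_x=\frac12-S_x^3$ and $\zeta=e^{2\pi i/L}$. In the sector with $N$ down spins, $-\Delta H=H_0+\Delta(U-N)$, where $H_0$ is the XX Hamiltonian and $U=\sum_xn_xn_{x+1}$. By the Jordan--Wigner transformation, $H_0$ has a basis of Slater determinants indexed by the subsets $X\subset\Z/L\Z$ with $|X|=N$. Put $F_X=\sum_{k\in X}\zeta^k$. In the state $X$, the eigenvalue of $H_0$ is $(-1)^{N-1}\Re F_X$, the momentum is $\sum_{k\in X}k$ modulo $L$, and the expectation of $U$ is $(N^2-|F_X|^2)/L$.

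Let $X\neq X'$ have the same nonzero momentum and the same eigenvalue of $H_0$. Up to multiples, the only rational linear relation among the powers of $\zeta$ is that their sum vanishes. Hence $1_X+1_{-X}=1_{X'}+1_{-X'}$, so that $X'\setminus X=-(X\setminus X')$. Since the momenta agree, the elements of $X\setminus X'$ add up to $0$. This set contains neither $0$ nor a pair $\{k,-k\}$, so it has at least three elements. The two-body operator $U$ therefore has no matrix element between $X$ and $X'$. If the expectations of $U$ were equal, then $F_{X'}\in\{F_X,\overline{F_X}\}$ and thus $X'=\pm X$. This is impossible at nonzero momentum.

By first-order perturbation theory, the spectrum in each of the given sectors is simple for small $\Delta\neq0$. The discriminant of $H_0+\Delta U$ in such a sector is thus a nonzero polynomial in $\Delta$ with algebraic coefficients. It cannot vanish at a transcendental number.

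Outside the sector of zero momentum, the given basis therefore agrees with a Bethe basis up to order and phases. That sector has dimension $2+(2^L-2)/L$, and the last claim follows from Theorem \ref{thm:main} with $\beta=\theta=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ARFS} H.~Abdul-Rahman, C.~Fischbacher and G.~Stolz, Entanglement bounds in the XXZ quantum spin chain, Ann. Henri Poincar\'e \textbf{21} (2020), 2327--2366.

\bibitem{AFC} V.~Alba, M.~Fagotti and P.~Calabrese, Entanglement entropy of excited states, J. Stat. Mech. (2009), P10020.

\bibitem{Araki} H.~Araki, Gibbs states of a one dimensional quantum lattice, Commun. Math. Phys. \textbf{14} (1969), 120--157.

\bibitem{BN} B.~Bauer and C.~Nayak, Area laws in a many-body localized state and its implications for topological order, J. Stat. Mech. (2013), P09005.

\bibitem{Baxter} R.~J.~Baxter, \emph{Exactly Solved Models in Statistical Mechanics}, Academic Press, 1982.

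\bibitem{BW} V.~Beaud and S.~Warzel, Bounds on the entanglement entropy of droplet states in the XXZ spin chain, J. Math. Phys. \textbf{59} (2018), 012109.

\bibitem{BH} F.~G.~S.~L.~Brand\~ao and A.~W.~Harrow, Quantum de Finetti theorems under local measurements with applications, Commun. Math. Phys. \textbf{353} (2017), 469--506.

\bibitem{BR} O.~Bratteli and D.~W.~Robinson, \emph{Operator Algebras and Quantum Statistical Mechanics 2}, 2nd ed., Springer, 1997.

\bibitem{CY} Y.~Chiba and Y.~Yoneta, Exact thermal eigenstates of nonintegrable spin chains at infinite temperature, Phys. Rev. Lett. \textbf{133} (2024), 170404.

\bibitem{EK1} A.~Elgart and A.~Klein, Localization in the random XXZ quantum spin chain, arXiv:2210.14873.

\bibitem{EK2} A.~Elgart and A.~Klein, Many-body localization for the random XXZ spin chain in fixed energy intervals, arXiv:2602.01441.

\bibitem{FO} C.~Fischbacher and O.~Ogunkoya, Entanglement entropy bounds in the higher spin XXZ chain, J. Math. Phys. \textbf{62} (2021), 101901.

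\bibitem{FS} C.~Fischbacher and R.~Schulte, Lower bound to the entanglement entropy of the XXZ spin ring, arXiv:2007.00735.

\bibitem{Huang} Y.~Huang, Universal eigenstate entanglement of chaotic local Hamiltonians, Nucl. Phys. B \textbf{938} (2019), 594--604.

\bibitem{IMP} E.~Ilievski, M.~Medenjak and T.~Prosen, Quasilocal conserved operators in the isotropic Heisenberg spin-$1/2$ chain, Phys. Rev. Lett. \textbf{115} (2015), 120601.

\bibitem{IMPZ} E.~Ilievski, M.~Medenjak, T.~Prosen and L.~Zadnik, Quasilocal charges in integrable lattice systems, J. Stat. Mech. (2016), 064008.

\bibitem{KLW} J.~P.~Keating, N.~Linden and H.~J.~Wells, Spectra and eigenstates of spin chain Hamiltonians, Commun. Math. Phys. \textbf{338} (2015), 81--102.

\bibitem{KRS} P.~P.~Kulish, N.~Yu.~Reshetikhin and E.~K.~Sklyanin, Yang--Baxter equation and representation theory I, Lett. Math. Phys. \textbf{5} (1981), 393--403.

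\bibitem{LMVR} T.~LeBlond, K.~Mallayya, L.~Vidmar and M.~Rigol, Entanglement and matrix elements of observables in interacting integrable systems, Phys. Rev. E \textbf{100} (2019), 062134.

\bibitem{SKVR} R.~\'Swi\k{e}tek, M.~Kliczkowski, L.~Vidmar and M.~Rigol, One-body purity, non-Gaussianity, and entanglement in interacting integrable models, arXiv:2607.01326.

\bibitem{VHBR} L.~Vidmar, L.~Hackl, E.~Bianchi and M.~Rigol, Entanglement entropy of eigenstates of quadratic fermionic Hamiltonians, Phys. Rev. Lett. \textbf{119} (2017), 020601.

\bibitem{WVHC} M.~M.~Wolf, F.~Verstraete, M.~B.~Hastings and J.~I.~Cirac, Area laws in quantum systems: mutual information and correlations, Phys. Rev. Lett. \textbf{100} (2008), 070502.

\bibitem{ZF} A.~B.~Zamolodchikov and V.~A.~Fateev, A model factorized $S$-matrix and an integrable spin-1 Heisenberg chain, Sov. J. Nucl. Phys. \textbf{32} (1980), 298--303.

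\bibitem{ZZ} A.~B.~Zamolodchikov and Al.~B.~Zamolodchikov, Factorized $S$-matrices in two dimensions as the exact solutions of certain relativistic quantum field theory models, Ann. Phys. \textbf{120} (1979), 253--291.

\bibitem{ZAK} Z.~Zhang, A.~Ahmadain and I.~Klich, Novel quantum phase transition from bounded to extensive entanglement, Proc. Natl. Acad. Sci. USA \textbf{114} (2017), 5142--5146.

\end{thebibliography}

\end{document}
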